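\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{recollection}[equation]{Recollection}
\newtheorem{observation}[equation]{Observation}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem{warning}[equation]{Warning}
\newtheorem{strategy}[equation]{Proof Strategy}
\newtheorem{overview}[equation]{Linear Overview}
\newtheorem{conventions}[equation]{Conventions}

\newcommand{\A}{\mathbf{A}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\QQ}{\mathbf{Q}}
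\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ebar}{\overline{E}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Pihat}{\widehat{\Pi}}
\newcommand{\B}{\mathrm{B}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}

\title{\Large Grothendieck's Hom-conjecture for affine varieties\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In characteristic $p$, the étale homotopy type of a product of affine varieties is much larger than the product of their étale homotopy types.
We show that this excess makes maps between étale homotopy types rigid.
Let $E$ be a function field of characteristic $p$, for example an infinite finitely generated field.
We prove that every open homomorphism over $G_E$, from the fundamental group of a normal $E$-variety to that of a normal affine $E$-variety, comes from a unique dominant morphism of perfections.
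This is the Hom-form of Grothendieck's anabelian conjecture for affine targets, in every dimension and with no hyperbolicity hypothesis.
\end{abstract}

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

Write $\Pihat(X)$ for the profinite étale homotopy type of a scheme $X$.
For varieties $X$ and $Y$ over an algebraically closed field $k$, there is a Künneth map
\[
\Pihat(X\times Y)\to \Pihat(X)\times\Pihat(Y).
\]
For proper varieties it is an equivalence. This is a theorem of Chough \cite[Theorem 5.3]{Cho}, whose proof was completed by Haine \cite{Hai}; see also \cite{HHW}.
For affine varieties in characteristic $p$ it is not an equivalence, as the cover $z^p-z=xy$ of $\A^1\times\A^1$ shows.
Such covers depend on the products of functions on $X$ with functions on $Y$. One can therefore ask whether they let the homotopy type see algebraic morphisms.

This is the subject of the Hom-conjecture in Grothendieck's letter to Faltings \cite{Gro}.
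It predicts that, for suitable varieties over a finitely generated field, dominant morphisms correspond to open homomorphisms of fundamental groups.
In characteristic $0$, Mochizuki proved it when the target is a hyperbolic curve \cite[Theorem A]{Moc}.
In higher dimensions it fails as stated, and a cohomological condition has to be added \cite{Car}.
In characteristic $p$, Tamagawa and Stix proved the version for \emph{isomorphisms} of affine hyperbolic curves \cite{Tam97,Sti}.
Achinger showed that all connected affine $\FF_p$-schemes are $K(\pi,1)$'s, and suggested that very strong anabelian statements might hold for them \cite{Ach}.
However, we know of no affine curve in characteristic $p$ for which the Hom-form has been established.

In this paper we prove it for all normal affine targets.
By a \emph{function field of characteristic $p$} we mean a finitely generated transcendental extension of a perfect field of characteristic $p$.
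Every infinite finitely generated field of characteristic $p$ is one, and so is $k(t)$.

\begin{theorem}[Theorem \ref{thm:main}]\label{intro:main}
Let $E$ be a function field of characteristic $p$.
Let $X$ and $Y$ be normal, geometrically connected varieties over $E$, with $Y$ affine.
Then the natural map
\[
\Hom_E^{\mathrm{dom}}(X^{\perf},Y)\longrightarrow
\Hom^{\mathrm{open}}_{G_E}\bigl(\pi_1(X),\pi_1(Y)\bigr)\big/\pi_1(Y_{\Ebar})
\]
is a bijection.
\end{theorem}

The left side is the set of dominant $E$-morphisms.
The right side is the set of open homomorphisms over the absolute Galois group $G_E$, taken up to conjugation by the geometric fundamental group of $Y$.
The perfection is unavoidable, since $X^{\perf}\to X$ induces an equivalence of étale sites.
In terms of homotopy types, the theorem reads as follows.

\begin{corollary}[Corollary \ref{cor:homotopy}]\label{intro:homotopy}
In the situation of Theorem \ref{intro:main}, the subspace of
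\[
\Map_{\B G_E}\bigl(\Pihat(X),\Pihat(Y)\bigr)
\]
consisting of the maps that are open on $\pi_1$ is equivalent to the set $\Hom_E^{\mathrm{dom}}(X^{\perf},Y)$.
\end{corollary}

\begin{remark}
The theorem applies to constant varieties $Y=Y_0\times_k\Spec E$, where $E$ is a function field over $k$.
If the Künneth formula held, then $\pi_1(Y)$ would be $\pi_1(Y_0)\times G_E$, and compatibility with $G_E$ would impose no condition.
So for constant varieties, all of the rigidity supplied by the base field comes from the failure of that formula.
\end{remark}

\begin{remark}
The new content of Theorem \ref{intro:main} is surjectivity.
Injectivity statements of this kind are due to Tamagawa \cite{Tam02}; see also \cite{AS}.

Two earlier results on morphisms in characteristic $p$ are close to ours.
Carlson, Haine, and Wolf reconstruct morphisms over infinite finitely generated fields from morphisms of étale \emph{topoi} \cite{CHW}. Their input includes the map on closed points.
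Saïdi and Tamagawa treat open homomorphisms between absolute Galois groups of global function fields, under hypotheses on decomposition and inertia groups \cite{ST}.
We assume nothing about points, decomposition groups, or inertia groups.
\end{remark}

\begin{warning}
The hypothesis on $E$ cannot be dropped.
For finite $E$, the abelian group $G_E$ acts faithfully on $H^1(\A^1_{\Ebar},\FF_p)$.
So the inner automorphisms of $\pi_1(\A^1_E)$ give uncountably many classes on the right side of Theorem \ref{intro:main}, while the left side is countable.
We do not settle the corrected conjecture over finite fields.
Our method uses wild covers, and says nothing about tame fundamental groups or proper targets.
\end{warning}

\begin{strategy}
We may assume that $E$ is a function field over an algebraically closed field $k$.
Let $\phi$ be an open homomorphism.
Given a function $f$ on the universal cover of $Y$, we have to produce a function on the universal cover of $X$.
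Up to an additive constant, $f$ is determined by the family of Artin--Schreier characters $[cf]$ with $c\in k$.
So we first show that $\phi$ pulls this family back to a family of the same form.

For this we forget $E$ and work over $k$.
A unit $u$ on a cover of $Y$ gives maps to curves over $k$, and hence homomorphisms to free pro-$\ell$ groups.
Using the Hodge index theorem, we show that their composites with $\phi$ factor through a single fibration of a $k$-model of $X$ over a curve.
The pullbacks of all the characters $[cu]$ then come from that curve.

Now let $a\in E\smallsetminus k$ and write $a=u+u'$ as a sum of two units.
Since $\phi$ lies over $G_E$, it preserves $[ca]$.
So we obtain a decomposition of $[ca]$ into pieces that come from two different fibrations.
Restricting to a fiber of one of them shows that the other piece is algebraic in $c$.
This gives an additive map on functions. A functional equation shows that it lifts to a ring homomorphism.
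\end{strategy}

\begin{overview}
Section \ref{sec:pencils} sets up a Galois-theoretic language for fibrations over curves and proves the splitting result just described.
Section \ref{sec:free} shows that ramified free pro-$\ell$ quotients come from such fibrations.
Section \ref{sec:open} proves Theorem \ref{intro:main} and Corollary \ref{intro:homotopy}.
The functional equation is solved in Appendix \ref{app:equation}.
\end{overview}

\begin{conventions}
A \emph{variety} is a normal, separated, geometrically connected scheme of finite type over a field.
We fix a prime $\ell\neq p$.
For a field $L$ with algebraic closure $\overline{L}$, we write $G_L=\Aut(\overline{L}/L)$.
Homomorphisms of profinite groups are continuous, and \emph{open} means having open image.
A finitely generated field extension induces an open homomorphism of absolute Galois groups. Hence a dominant morphism of varieties induces an open homomorphism of fundamental groups. We use these two facts without comment.
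\end{conventions}

\section{Pencils}\label{sec:pencils}

In this section we study characters that come from one-variable subfields.
The result we need later is Lemma \ref{lem:splitting}.

\begin{notation}
Let $k$ be an algebraically closed field of characteristic $p$, and fix an isomorphism $\ZZ_\ell(1)\cong\ZZ_\ell$ over $k$.
Let $K$ be a finitely generated extension of $k$, and put $G=\Aut(\Kbar/K)$.
For an algebraically closed field $P$ with $k\subset P\subset\Kbar$, write $N_P\subset G$ for the subgroup fixing $P$ pointwise.
\end{notation}

\begin{definition}
A \emph{pencil} is an algebraically closed subfield of $\Kbar$ of transcendence degree $1$ over $k$.
Let $\rho$ be a homomorphism defined on an open subgroup $U\subset G$.
\begin{enumerate}
\item For an algebraically closed field $k\subset P\subset\Kbar$, we say that $\rho$ \emph{descends to $P$} if it is trivial on $N_P\cap U$.
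\item We say that $\rho$ is \emph{ramified} if it is nontrivial on $I\cap U$, where $I$ is the inertia group of some valuation of $\Kbar$ that is trivial on $k$.
\end{enumerate}
\end{definition}

\begin{observation}\label{obs:shrink}
If the target of $\rho$ is torsion-free, then neither property changes when $U$ is shrunk.
If $U$ fixes an element of $P\smallsetminus k$, where $P$ is a pencil, then $U$ stabilizes $P$. In that case $N_P\cap U$ is normal in $U$.
\end{observation}

\begin{lemma}\label{lem:unique}
A nonzero homomorphism $\xi\colon U\to\ZZ_\ell$ descends to at most one pencil.
\end{lemma}

\begin{proof}
Let $P\neq Q$ be pencils, and choose $x\in P\smallsetminus k$ and $y\in Q\smallsetminus k$.
These are algebraically independent.
Shrink $U$ so that it fixes both.
The map $U\to G_{k(x,y)}$ is open and $G_{k(x,y)}\to G_{k(x)}\times G_{k(y)}$ is surjective.
So the kernels $N_P\cap U$ and $N_Q\cap U$ of the two projections generate an open subgroup of $U$.
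A nonzero homomorphism to $\ZZ_\ell$ cannot vanish on it.
\end{proof}

Next we introduce the two kinds of characters that we use.

\begin{notation}\label{ntn:characters}
Let $A\supset k$ be a domain on which $G$ acts by $k$-automorphisms with open stabilizers.
Assume that every equation $z^p-z=f$ has a solution in $A$, and that every unit has an $\ell$-th root.
The field $\Kbar$ is an example.

For $f\in A$, choose $z$ with $z^p-z=f$.
The \emph{Artin--Schreier character} $[f]$ is the homomorphism $\sigma\mapsto\sigma z-z$ from the stabilizer of $f$ to $\FF_p$.
For $u\in A^\times$, the \emph{Kummer character} $\kappa(u)$ is the homomorphism from the stabilizer of $u$ to $\ZZ_\ell$ given by the action on a compatible system of $\ell^n$-th roots of $u$.
Wherever both sides are defined, we have
\[
[f+f']=[f]+[f'],\qquad [f^p]=[f],\qquad \kappa(uu')=\kappa(u)+\kappa(u').
\]
Both characters vanish on constants from $k$.
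Both are equivariant: for instance, $\kappa(\sigma u)(\tau)=\kappa(u)(\sigma^{-1}\tau\sigma)$.
\end{notation}

\begin{lemma}\label{lem:detect}
Let $k\subset P\subset\Kbar$ be algebraically closed, let $h\in\Kbar\smallsetminus P$, and let $U$ be an open subgroup fixing $h$.
\begin{enumerate}
\item There is $c\in k$ such that $[ch]$ is nontrivial on $N_P\cap U$.
\item There is an inertia group $I$ such that $\kappa(h)$ is nontrivial on $I\cap N_P\cap U$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $N_P\cap U$ is the absolute Galois group of a finitely generated extension $L$ of the rational function field $P(h)$.
The roots of the equations $z^p-z=ch$, for $c\in k$, generate an infinite separable extension of $P(h)$.
So they do not all lie in $L$, which proves (1).
For (2), take a discrete valuation of $L$ that is trivial on $P$ and nonzero on $h$.
\end{proof}

The next lemma is the source of all the functions that we construct.
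No assumption is made on how $\chi_1(c)$ and $\chi_2(c)$ depend on $c$.

\begin{lemma}\label{lem:splitting}
Let $P_1\neq P_2$ be pencils, let $a\in\Kbar$, and let $U$ be an open subgroup fixing $a$.
Suppose that for every $c\in k$ we have
\[
[ca]=\chi_1(c)+\chi_2(c)\quad\text{in }\Hom(U,\FF_p),
\]
where $\chi_i(c)$ descends to $P_i$.
Then there are $g\in P_1$ and an open subgroup $U'\subset U$ such that $\chi_1(c)=[cg]$ on $U'$ for all $c\in k$.
\end{lemma}

\begin{proof}
After a finite extension of $K$, we may assume that $U=G$, that $a\in K$, and that $L_i=P_i\cap K$ is transcendental over $k$.
Then $\chi_i(c)$ is inflated from a class in $H^1(L_i,\FF_p)$, which we denote in the same way.
The field $L_2$ has a $p$-basis with one element, and this element has no $p$-th root in $K$. Hence $K/L_2$ is separable.

We can therefore choose a smooth model $V$ of $K$, smooth curves $C_i$ with function fields $L_i$, and morphisms $h_i\colon V\to C_i$ with the following properties:
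the function $a$ is regular on $V$, the map $h_2$ is smooth and surjective, and $(h_1,h_2)\colon V\to C_1\times C_2$ is flat.

Let $y\in C_2$ be a closed point and let $D$ be a component of $h_2^{-1}(y)$.
By flatness $D$ dominates $C_1$.
So $[ca]$ and $h_1^*\chi_1(c)$ are unramified along $D$, and hence so is $h_2^*\chi_2(c)$.
Since $h_2$ is smooth, $\chi_2(c)$ is unramified at $y$.
Thus $\chi_2(c)\in H^1(C_2,\FF_p)$ for every $c$.

Now fix an irreducible curve $\Gamma\subset V$ that lies in a closed fiber of $h_2$ and dominates $C_1$.
All three classes are defined near the generic point of $\Gamma$, and $h_2^*\chi_2(c)$ restricts to zero there.
Hence
\[
\chi_1(c)|_{k(\Gamma)}=[\,c\cdot a|_\Gamma\,]\qquad\text{for all }c\in k.
\]
Embed the finite extension $k(\Gamma)$ of $L_1$ into $P_1$.
Let $g$ be the image of $a|_\Gamma$, and let $U'$ be the subgroup fixing $k(\Gamma)$.
\end{proof}

\section{Free quotients of fundamental groups}\label{sec:free}

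Over $\mathbf{C}$, free quotients of fundamental groups come from fibrations over curves. This goes back to Castelnuovo and de Franchis; see \cite{Ara} for open varieties.
In this section we prove a pro-$\ell$ version in characteristic $p$ for ramified quotients.
The use of the Hodge index theorem together with the Albanese map follows ideas in \cite{Tot,BT,BPS}.

\begin{recollection}[{free pro-$\ell$ groups \cite[\S\S7.7 and 8.6]{RZ}}]\label{rec:free}
Let $F$ be a free pro-$\ell$ group.
Every closed subgroup of $F$ is free, so $F$ is torsion-free.
The centralizer of a nontrivial element is isomorphic to $\ZZ_\ell$.
If $F$ is nonabelian, then its open subgroups are nonabelian, and every finitely generated closed normal subgroup of infinite index is trivial.
\end{recollection}

\begin{recollection}\label{rec:geometry}
Let $Z$ be a smooth projective $k$-variety of dimension $d\geq2$, with a very ample divisor $H$.
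For $\QQ$-divisors $L$ and $M$, put $(L,M)=L\cdot M\cdot H^{d-2}$.
\begin{enumerate}
\item If $(L,L)>0$, $(L,M)=0$, and $(M,M)\geq0$, then $(M,H)=0$.
This is the Hodge index theorem on a smooth surface cut out by members of $|H|$.
\item For a nonempty open subset $Z^\circ\subset Z$, Serre's generalized Albanese morphism $\alpha\colon Z^\circ\to A$ to a semiabelian variety induces an isomorphism on $H^1(-,\QQ_\ell)$ \cite[\S4]{SS}.
\end{enumerate}
\end{recollection}

\begin{lemma}\label{lem:albanese}
Let $Z^\circ\subset Z$ be as in Recollection \ref{rec:geometry}.
Let $D_1,\dots,D_r$ be smooth prime divisors of $Z$ whose union $W$ is connected and contained in $Z^\circ$.
Assume that the matrix $\bigl((D_i,D_j)\bigr)$ is singular.
Then every nonzero class $\eta\in H^1(Z^\circ,\QQ_\ell)$ that restricts to zero on each $D_i$ is pulled back along a dominant morphism from $Z^\circ$ to a (possibly singular) curve.
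\end{lemma}

\begin{proof}
Write $\eta=\alpha^*\eta_0$.
Let $B\subset A$ be the abelian subvariety generated by the sets $\alpha(D_i)-\alpha(D_i)$.
A signed sum of copies of $\alpha$ maps a product of copies of the $D_i$ onto $B$.
Classes in $H^1(A,\QQ_\ell)$ are additive, so $\eta_0$ pulls back to zero on this product. Hence $\eta_0|_B=0$.
Thus $\eta$ is pulled back along $\beta\colon Z^\circ\to A/B$.
The map $\beta$ is not constant, and it sends $W$ to a point.

Suppose that the image of $\beta$ has dimension at least $2$.
Embed $A/B$ in a projective space. Then $\beta$ is given by a linear system on $Z$ with no fixed components and no base points in $Z^\circ$.
Two general members $L$ and $L'$ miss $W$, have no common component, and meet.
So $(L,L)=(L,L')>0$, and $(L,D_i)=0$ for all $i$.

Choose a nonzero rational vector $(m_i)$ in the kernel of the matrix, and put $M=\sum|m_i|D_i$.
The off-diagonal entries of the matrix are nonnegative, so
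\[
(M,M)\geq\textstyle\bigl(\sum m_iD_i,\sum m_iD_i\bigr)=0.
\]
By Recollection \ref{rec:geometry}(1), we get $(M,H)=0$. This is impossible, since $M$ is effective and nonzero.
So the image of $\beta$ is a curve.
\end{proof}

\begin{proposition}\label{prop:fibration}
Let $V$ be a $k$-variety with function field $K$.
Let $\rho\colon\pi_1(V)\to F$ be a homomorphism to a free pro-$\ell$ group, with nonabelian image.
Assume that $\xi\circ\rho$ is ramified for some $\xi\colon F\to\ZZ_\ell$.
Then $\rho$ descends to a pencil.
\end{proposition}

\begin{proof}
If $V$ is a curve, take the pencil $\Kbar$. So let $\dim V\geq2$.
By Observation \ref{obs:shrink} and Recollection \ref{rec:free}, we may replace $K$ by a finite extension.
By de Jong's theorem \cite[Theorem 4.1]{dJ}, we may then assume that $V=Z\smallsetminus D$, with $Z$ smooth and projective and $D=\bigcup D_i$ a strict normal crossings divisor.
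We also replace $F$ by the image of $\rho$. It has finite rank, at least $2$.

Let $t_i\in F$ be the image of the canonical generator of the tame $\ell$-inertia along $D_i$. It is defined up to conjugacy.
Let $r_i$ be its class in $F^{\mathrm{ab}}\otimes\QQ_\ell$, and let $D^+$ be the union of the $D_i$ with $r_i\neq0$.
If $D^+$ were empty, then $\xi\circ\rho$ would factor through $\pi_1(Z)$ by purity. Since $Z$ is proper, it would be unramified.
So we can choose a connected component $W$ of $D^+$.

If $D_i$ meets $D_j$, then suitable conjugates of $t_i$ and $t_j$ commute, by Abhyankar's lemma.
They then lie in a common procyclic subgroup.
Hence the classes $r_i$ with $D_i\subset W$ span a single line.
Choose homomorphisms $\lambda,\eta\colon F\to\ZZ_\ell$ such that $\lambda$ is nonzero on this line, while $\eta\neq0$ vanishes on it.
We check the hypotheses of Lemma \ref{lem:albanese} for $\eta\circ\rho$ and $Z^\circ=Z\smallsetminus(D^+\smallsetminus W)$.

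By the Gysin sequence, $\sum_i\lambda(t_i)[D_i]=0$ in $H^2(Z,\QQ_\ell(1))$.
Intersect this relation with $D_j\cdot H^{d-2}$ for $D_j\subset W$.
Only the components of $W$ contribute, so the intersection matrix of $W$ is singular.

By purity, $\eta\circ\rho$ defines a nonzero class in $H^1(Z^\circ,\QQ_\ell)$.
Let $D_i\subset W$.
Since $k$ contains all roots of unity, the image of a decomposition group of $D_i$ centralizes $t_i$.
The centralizer of $t_i$ is isomorphic to $\ZZ_\ell$ and $\eta(t_i)=0$, so $\eta$ vanishes on the whole centralizer.
Hence the class restricts to zero on $D_i$.

By Lemma \ref{lem:albanese}, the character $\eta\circ\rho$ descends to a pencil $P$ that is the algebraic closure of a subfield of $K$.
So $\rho(N_P)$ is a normal subgroup of $F$ contained in $\ker\eta$.
Moreover, $N_P$ is the absolute Galois group of the compositum $KP$, and $KP$ is the function field of a $P$-variety that maps to $V$.
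That variety has finite $H^1(-,\FF_\ell)$, so $\rho(N_P)$ is finitely generated.
By Recollection \ref{rec:free}, it is trivial.
\end{proof}

A homomorphism defined on a variety over a function field could be ramified in infinitely many fibers of a model.
A free target rules this out:

\begin{corollary}\label{cor:fibration}
Let $E$ be a finitely generated extension of $k$, and let $X$ be an $E$-variety with function field $K$.
Let $\rho$ be a homomorphism from an open subgroup $\Pi\subset\pi_1(X)$ to a free pro-$\ell$ group $F$.
Assume that $\rho(\Pi\cap\pi_1(X_{\Ebar}))$ is nonabelian, and that $\xi\circ\rho$ is ramified for some $\xi\colon F\to\ZZ_\ell$.
Then $\rho$ descends to a pencil.
\end{corollary}

\begin{proof}
As before, we may replace $E$ and $K$ by finite extensions.
Applying de Jong's theorem over $\Ebar$, we may thus assume the following: $\Pi=\pi_1(X)$, and $X$ is the generic fiber of a morphism $V\to T$ of smooth $k$-varieties that has a section and is the complement of a relative normal crossings divisor in a smooth proper $T$-scheme with geometrically connected fibers.

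Put $\Delta=\pi_1(X_{\Ebar})$, and let $J$ be the kernel of the surjection $\pi_1(X)\to\pi_1(V)$.
For such a morphism, the pro-$\ell$ homotopy sequence is exact on the left \cite[Exposé XIII, Proposition 4.3 and Exemples 4.4]{SGA1}.
That is, $J\cap\Delta$ has trivial image in the maximal pro-$\ell$ quotient of $\Delta$.
Since $[J,\Delta]\subset J\cap\Delta$, the group $\rho(J)$ centralizes the nonabelian group $\rho(\Delta)$.
So $\rho(J)=1$, and Proposition \ref{prop:fibration} applies.
\end{proof}

\section{Open homomorphisms}\label{sec:open}

We now prove Theorem \ref{intro:main}, by constructing a ring homomorphism between the functions on the two universal covers.

\begin{notation}\label{ntn:setup}
Let $E$ be a function field of characteristic $p$, let $X$ and $Y$ be $E$-varieties, and let $\phi\colon\pi_1(X)\to\pi_1(Y)$ be an open homomorphism over $G_E$.
Here the fundamental groups are those of chosen universal covers $\widetilde{X}$ and $\widetilde{Y}$ over $E^{\mathrm{sep}}$. Put
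\[
R=\Ocal(\widetilde{X})^{\perf}\qquad\text{and}\qquad S=\Ocal(\widetilde{Y})^{\perf}.
\]
These are perfect domains containing $\Ebar$.
Let $K$ be the function field of $X$, and embed the function field of $\widetilde{X}$ in $\Kbar$.
The group $G=\Aut(\Kbar/K)$ acts on $S$ through $\phi$.
Because $\phi$ lies over $G_E$, the actions of $G$ on $\Kbar$ and on $S$ agree on $\Ebar$.

Until Theorem \ref{thm:rings}, we assume that $E$ is finitely generated and transcendental over the algebraically closed field $k$.
\end{notation}

The ring $S$ has many units. This follows from the familiar device of adding $p$-th powers to obtain finite étale maps; compare \cite{Ked}.

\begin{lemma}\label{lem:units}
The ring $S$ satisfies the hypotheses of Notation \ref{ntn:characters}. Moreover, let $f\in S$.
\begin{enumerate}
\item There is $y\in S^\times$ with $f=y+y^{-p}$.
\item There are $u_1,u_2\in S$ with $f=u_1-u_2$, such that $u_i$ and $1-u_i$ are units.
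\end{enumerate}
\end{lemma}

\begin{proof}
If $Q\in S[T]$ is monic and nonconstant, and $Q'$ is invertible modulo $Q$, then $Q$ defines a finite étale cover of $\widetilde{Y}^{\perf}$. So $Q$ has a root in $S$.
This gives the first claim.
For (1), take $Q=T^{p+1}-fT^p+1$, whose derivative is $T^p$.
For (2), put $Q_0=T(T-1)(T+f)(T+f-1)$ and take $Q=TQ_0^p-1$, whose derivative is $Q_0^p$.
Let $u_2$ be a root and put $u_1=u_2+f$.
\end{proof}

\begin{observation}\label{obs:open}
Since $\phi$ is open and lies over $G_E$, it is open on geometric fundamental groups.
Also, $N_{\Ebar}$ surjects onto $\pi_1(X_{\Ebar})$.
So Lemma \ref{lem:detect}, applied to the function field of $Y$, gives the following.
\begin{enumerate}
\item Let $f\in S$. If the characters $[cf]$, for $c\in k$, vanish on a common open subgroup of $G$, then $f\in k$.
\item If $u\in S^\times\smallsetminus\Ebar$, then $\kappa(u)$ does not descend to $\Ebar$. In particular $\kappa(u)\neq0$, and every pencil $P$ to which $\kappa(u)$ descends satisfies $P\cap\Ebar=k$.
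\end{enumerate}
\end{observation}

The first step attaches a pencil of $\Kbar$ to each nonconstant unit of $S$.

\begin{proposition}\label{prop:pencil}
Let $u\in S^\times\smallsetminus k$.
Then $\kappa(u)$ descends to a unique pencil $P_u$.
Moreover, there is an open subgroup of $G$ on which all the characters $[cu]$, for $c\in k$, descend to $P_u$.
\end{proposition}

\begin{proof}
Uniqueness is Lemma \ref{lem:unique}.
If $u\in\Ebar$, take the algebraic closure of $k(u)$.
So assume that $u\notin\Ebar$.

First suppose that $\kappa(u)$ is ramified.
Let $c\in k^\times$ and choose $z\in S$ with $z^p-z=cu$.
The elements $z+j$, for $j\in\FF_p$, are units.
So $z$ defines a morphism from the perfection of a finite étale cover of $Y$ to the curve $C=\A^1_k\smallsetminus\FF_p$.
The maximal pro-$\ell$ quotient $F$ of $\pi_1(C)$ is free of rank $p\geq2$.
Composing with $\phi$ gives a homomorphism $\rho$ from an open subgroup of $\pi_1(X)$ to $F$.
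Since $z\notin\Ebar$, the geometric subgroup has open image in $F$.
The characters $\kappa(z+j)$ factor through $\rho$, and their sum is the ramified character $\kappa(u)$.
By Corollary \ref{cor:fibration}, both $\kappa(z)$ and $\kappa(u)$ descend to a pencil $P$.
By Lemma \ref{lem:unique} applied to $\kappa(u)$, this pencil does not depend on $c$.

Let $U$ be an open subgroup fixing $u$ and an element of $P\smallsetminus k$. It does not depend on $c$ either.
Let $U_z\subset U$ be the stabilizer of $z$.
Both $U_z$ and $N_P\cap U$ are normal in $U$.
Take $\sigma\in N_P\cap U$ and write $\sigma z=z+j$.
For $\tau\in U_z$, the commutator $\sigma^{-1}\tau\sigma\tau^{-1}$ lies in $N_P\cap U_z$, so
\[
\kappa(z+j)(\tau)=\kappa(z)(\sigma^{-1}\tau\sigma)=\kappa(z)(\tau).
\]
By Observation \ref{obs:open}(2), the unit $(z+j)/z$ lies in $\Ebar$. This forces $j=0$.
Hence $[cu]$ vanishes on $N_P\cap U$, as required.

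It remains to show that $\kappa(u)$ is always ramified.
Suppose not, and choose $a\in\Ebar\smallsetminus k$.
By Lemma \ref{lem:detect}(2), the character $\kappa(au)$ is ramified.
So it descends to a pencil $P$, and $a\notin P$ by Observation \ref{obs:open}(2).
By Lemma \ref{lem:detect}(2) again, $\kappa(a)$ is nontrivial on the intersection of $N_P$ with some inertia group.
But both $\kappa(u)$ and $\kappa(au)$ vanish on an open subgroup of that intersection, a contradiction.
\end{proof}

The second step reconstructs functions up to additive constants.

\begin{proposition}\label{prop:theta}
For every $f\in S$ there is $g\in\Kbar$, unique modulo $k$, such that
\begin{equation}\label{eq:theta}
[cf]=[cg]\qquad\text{for all }c\in k
\end{equation}
on a common open subgroup of $G$.
The resulting map $\theta\colon S/k\to\Kbar/k$ has the following properties.
\begin{enumerate}
\item It is $k$-linear, injective, and $G$-equivariant. It commutes with $p$-th powers and is the identity on $\Ebar/k$.
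\item For $f\in S$ and $n\geq1$, every lift of $\theta(f^n)$ is algebraic over $k(g)$, where $g$ lifts $\theta(f)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:detect}(1) with $P=k$.
The set $M$ of those $f$ for which $g$ exists is a $k$-subspace of $S$ containing $\Ebar$.
By Lemma \ref{lem:units}(2), it suffices to show that $M$ contains every $u\in S\smallsetminus\Ebar$ such that $u$ and $1-u$ are units.

Let $a\in\Ebar\smallsetminus k$, and put $P_1=P_{au}$ and $P_2=P_{a(1-u)}$.
By Proposition \ref{prop:pencil}, there is an open subgroup on which we have, for all $c\in k$,
\[
[ca]=[c\cdot au]+[c\cdot a(1-u)],
\]
with the two terms descending to $P_1$ and $P_2$ respectively.
On the left we may regard $a$ as an element of $\Kbar$.
If $P_1=P_2$, then $a\in P_1$ by Lemma \ref{lem:detect}(1), contrary to Observation \ref{obs:open}(2).
So $P_1\neq P_2$, and Lemma \ref{lem:splitting} shows that $au\in M$.
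The same holds for $(a+1)u$. Hence $u\in M$.

In (1), injectivity is Observation \ref{obs:open}(1).
Compatibility with $p$-th powers follows from $[cf^p]=[c^{1/p}f]$.
The other claims follow from uniqueness.

For (2), let $u\in S^\times\smallsetminus k$.
By Proposition \ref{prop:pencil} and Lemma \ref{lem:detect}(1), we have $\theta(u)\in P_u/k$.
Also $P_{u^m}=P_u$ for $m\neq0$, because $\kappa(u^m)=m\kappa(u)$.
Now let $f\in S\smallsetminus k$, and write $f=y+y^{-p}$ by Lemma \ref{lem:units}(1).
Every power of $f$ is a Laurent polynomial in $y$, so $\theta(f^n)\in P_y/k$ for all $n$.
Since $\theta(f)\neq0$, the pencil $P_y$ is the algebraic closure of $k(g)$.
\end{proof}

The third step fixes the constants and proves multiplicativity.

\begin{proposition}\label{prop:Theta}
There is a unique $G$-equivariant homomorphism of $\Ebar$-algebras $\Theta\colon S\to\Kbar$. It is injective.
\end{proposition}

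\begin{proof}
Write $\equiv$ for congruence modulo $k$, and put $q=p^2$.
Let $f\in S\smallsetminus\Ebar$, let $g$ lift $\theta(f)$, and let $a\in\Ebar\smallsetminus k$.
Since $\theta$ is injective, $g\notin\Ebar$. So $g$ and $a$ are algebraically independent over $k$.
For $t\in k$ we have $\theta(f+ta)\equiv g+ta$ and
\[
\theta\bigl((f+ta)^{q+1}\bigr)\equiv\theta(f^{q+1})+t\,\theta(af^q)+t^q\theta(a^qf)+t^{q+1}a^{q+1}.
\]
By Proposition \ref{prop:theta}(2) and Lemma \ref{lem:equation}, there are $\mu,\nu\in k$ such that
\begin{equation}\label{eq:munu}
\begin{gathered}
\theta(f^{q+1})\equiv g^{q+1}+\mu g^q+\nu g,\\
\theta(af^q)\equiv a(g^q+\nu),\qquad \theta(a^qf)\equiv a^q(g+\mu).
\end{gathered}
\end{equation}
The first congruence shows that $\mu$ and $\nu$ do not depend on $a$.
Put $\Theta(f)=g+\mu$. For $f\in\Ebar$, put $\Theta(f)=f$.
The last congruence in \eqref{eq:munu} and the $k$-linearity of $\theta$ give
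\begin{equation}\label{eq:Theta}
\theta(bf)\equiv b\,\Theta(f)\qquad\text{for all }b\in\Ebar\text{ and }f\in S.
\end{equation}
Since $\Ebar\neq k$, this property determines $\Theta(f)$.
It follows that $\Theta$ is $\Ebar$-linear and $G$-equivariant, and that it commutes with $p$-th powers.
It is injective because $\theta$ is.

Now \eqref{eq:Theta} gives $\theta(af^q)\equiv a(g+\mu)^q$. Comparing with \eqref{eq:munu}, we find $\nu=\mu^q$.
So the first congruence in \eqref{eq:munu} says that
\[
\delta(f)=\Theta(f^{q+1})-\Theta(f)^{q+1}
\]
lies in $k$. This is also true for $f\in\Ebar$.
As $\delta(af)=a^{q+1}\delta(f)$ lies in $k$ as well, we get $\delta(f)=0$ for all $f\in S$.
Apply this to $f_1+tf_2$ for all $t\in k$, and compare the coefficients of $t$. This gives
\[
\Theta(f_1^qf_2)=\Theta(f_1)^q\,\Theta(f_2)=\Theta(f_1^q)\,\Theta(f_2).
\]
Since $S$ is perfect, $\Theta$ is multiplicative.

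Finally, let $\Theta'$ be any equivariant homomorphism of $\Ebar$-algebras.
Then $g=\Theta'(f)$ satisfies \eqref{eq:theta}. So $\Theta'$ satisfies \eqref{eq:Theta}, and $\Theta'=\Theta$.
\end{proof}

We return to an arbitrary function field $E$.
The following form of the main result does not require $Y$ to be affine.

\begin{theorem}\label{thm:rings}
In the situation of Notation \ref{ntn:setup}, there is a unique $\phi$-equivariant homomorphism of $\Ebar$-algebras
\[
\Theta\colon\Ocal(\widetilde{Y})^{\perf}\to\Ocal(\widetilde{X})^{\perf}.
\]
It is injective.
\end{theorem}

\begin{proof}
Let $E$ be finitely generated and transcendental over the perfect field $k_0$, and let $k\subset E^{\mathrm{sep}}$ be the algebraic closure of $k_0$.
Base change from $E$ to $Ek$ does not change $R$ or $S$.
It replaces $G$ by a closed normal subgroup $G'$, and $\phi$ restricts to an open homomorphism over $G_{Ek}$.
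Proposition \ref{prop:Theta} gives a unique $G'$-equivariant homomorphism of $\Ebar$-algebras $\Theta\colon S\to\Kbar$, and it is injective.
For $\sigma\in G$, the map $\sigma\Theta\sigma^{-1}$ is another one. So $\Theta$ is $G$-equivariant.

It remains to show that $\Theta(S)\subset R$.
The kernel of $G\to\pi_1(X)$ acts trivially on $S$.
So $\Theta$ takes values in the perfection $\widetilde{K}$ of the function field of $\widetilde{X}$.
Every valuation of $\widetilde{K}$ lying over a prime divisor of $X$ has value group $\ZZ[1/p]$.
If $y\in S^\times$, then $\Theta(y)$ has $\ell^n$-th roots in $\widetilde{K}$ for all $n$, so all these valuations vanish on it.
By normality, $\Theta(y)\in R^\times$.
Now apply Lemma \ref{lem:units}(1).
\end{proof}

\begin{theorem}\label{thm:main}
Let $E$ be a function field of characteristic $p$, and let $X$ and $Y$ be $E$-varieties with $Y$ affine.
Then the natural map
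\[
\Hom_E^{\mathrm{dom}}(X^{\perf},Y)\longrightarrow
\Hom^{\mathrm{open}}_{G_E}\bigl(\pi_1(X),\pi_1(Y)\bigr)\big/\pi_1(Y_{\Ebar})
\]
is a bijection.
\end{theorem}

\begin{proof}
A morphism $h\colon X^{\perf}\to Y$ induces the class of $\phi$ exactly when it lifts to a $\phi$-equivariant morphism $\widetilde{X}^{\perf}\to\widetilde{Y}^{\perf}$ over $\Ebar$.
Since $Y$ is affine, $\widetilde{Y}^{\perf}=\Spec S$.
By Theorem \ref{thm:rings}, there is exactly one such equivariant morphism.
It covers the morphism $h$ given by
\[
\Ocal(Y)\subset S^{\pi_1(Y)}\xrightarrow{\ \Theta\ }R^{\pi_1(X)}=\Ocal(X)^{\perf}.
\]
This ring map is injective, so $h$ is dominant.
\end{proof}

We end with the homotopical form of the theorem and two examples.

\begin{corollary}\label{cor:homotopy}
In the situation of Theorem \ref{thm:main}, the functor $\Pihat$ identifies the set $\Hom_E^{\mathrm{dom}}(X^{\perf},Y)$ with the space of maps $\Pihat(X)\to\Pihat(Y)$ over $\B G_E$ that are open on $\pi_1$.
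\end{corollary}

\begin{proof}
Every connected affine $\FF_p$-scheme is a $K(\pi,1)$ \cite[Theorem 1.1.1]{Ach}, so $\Pihat(Y)\simeq\B\pi_1(Y)$.
Hence the space in question is the homotopy quotient of the set of open homomorphisms over $G_E$ by the conjugation action of $\pi_1(Y_{\Ebar})$.
By Theorem \ref{thm:main}, it suffices to show that this action is free.
Suppose that $\gamma\in\pi_1(Y_{\Ebar})$ centralizes the image of $\phi$.
Then $\Theta\circ\gamma$ is $\phi$-equivariant and $\Ebar$-linear, so it equals $\Theta$.
As $\Theta$ is injective, $\gamma$ acts trivially on $\Spec S=\widetilde{Y}^{\perf}$. So $\gamma=1$.
\end{proof}

\begin{example}
Take $Y=\A^1_E$.
For every $E$-variety $X$, the maps $\Pihat(X)\to\Pihat(\A^1_E)$ over $\B G_E$ that are open on $\pi_1$ correspond to the elements of $\Ocal(X)^{\perf}\smallsetminus E^{\perf}$.
So the profinite space $\Pihat(\A^1_E)$ classifies nonconstant regular functions on perfections.
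\end{example}

\begin{example}
Let $X$ and $Y$ be smooth affine curves over an infinite finitely generated field $E$ of characteristic $p$.
Every open homomorphism $\pi_1(X)\to\pi_1(Y)$ over $G_E$ comes from a unique nonconstant morphism $X^{\perf}\to Y$.
This is the analogue, for affine curves and their full fundamental groups, of Mochizuki's theorem. It includes isotrivial and nonhyperbolic curves.
\end{example}

\appendix

\section{A functional equation}\label{app:equation}

Here we prove the elementary lemma used in Proposition \ref{prop:Theta}.
The first paragraph of the proof is the classical argument of Zariski and Matsusaka for Bertini's theorem.

\begin{lemma}\label{lem:equation}
Let $k$ be algebraically closed of characteristic $p$, and put $q=p^2$.
Let $x,y,b_0,b_1,b_q$ be elements of a field containing $k$, with $x$ and $y$ algebraically independent over $k$.
Suppose that for every $t\in k$, the element
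\[
B(t)=b_0+tb_1+t^qb_q+t^{q+1}y^{q+1}
\]
is algebraic over $k(x+ty)$.
Then there are $\mu,\nu\in k$ such that, modulo $k$,
\[
b_0\equiv x^{q+1}+\mu x^q+\nu x,\qquad b_1\equiv y(x^q+\nu),\qquad b_q\equiv y^q(x+\mu).
\]
\end{lemma}

\begin{proof}
For every infinite set $T\subset k$, each $b_i$ is a $k$-linear combination of the $B(t)$ with $t\in T$.
In particular $L=k(x,y,b_0,b_1,b_q)$ is finite over $k(x,y)$.
Let $L_t$ be the separable algebraic closure of $k(x+ty)$ in $L$.
For $t\neq t'$, the elements $x+ty$ and $x+t'y$ are algebraically independent generators of $k(x,y)$.
So $L_t(y)$ and $L_{t'}(y)$ are linearly disjoint over $k(x,y)$.
Since $L/k(x,y)$ has only finitely many separable subextensions, $L_t=k(x+ty)$ for all but finitely many $t$.
For these $t$ we have $B(t)\in k(x+ty)^{\perf}$. Hence $b_i\in k(x,y)^{\perf}$.

If such a $B(t)$ has a pole in the affine plane, then it has one along a line $x+ty=c$. This line is one of the finitely many polar curves of the $b_i$.
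So $B(t)\in k[x+ty]^{\perf}$ for all but finitely many $t$, and $b_i\in k[x,y]^{\perf}$.

For $m\in\ZZ[1/p]$ with $m>0$, let $B_m(t)$ be the part of $B(t)$ that is homogeneous of degree $m$ in $x$ and $y$.
Let $\gamma_m(t)$ be its coefficient of $x^m$. Then
\[
B_m(t)=\gamma_m(t)\,(x+ty)^m
\]
holds for infinitely many $t$, and hence identically in $t$.
On the left, $t$ occurs only with exponents in $\Sigma=\{0,1,q,q+1\}$.
Comparing the coefficients of $x^m$ and of $y^m$, we see that every exponent $e$ occurring in $\gamma_m$ satisfies $e\in\Sigma$ and $e+m\in\Sigma$.
So $\gamma_m=0$ unless $m\in\{1,q-1,q,q+1\}$.
For $m=q-1$ the only possible exponent is $e=1$. Then $t^2$ would occur in the coefficient of $x^{q-2}y$, which is excluded because $q\geq4$.

Therefore, up to terms of degree $0$ in $x$ and $y$,
\[
B(t)=\beta(x+ty)^{q+1}+(\mu+\mu't)(x+ty)^q+(\nu+\nu't^q)(x+ty)
\]
for some $\beta,\mu,\mu',\nu,\nu'\in k$.
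The coefficient of $t^{q+1}$ gives $\beta=1$ and $\mu'=\nu'=0$.
The coefficients of $1$, $t$, and $t^q$ give the three congruences.
\end{proof}

\end{document}
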